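# Diffeomorphism finiteness and codimension four at the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove every hypothesis on Ricci curvature from the Anderson–Cheeger finiteness theorem for manifolds that are noncollapsed at all small scales, and bound the topology linearly by $\int|Rm|^{n/2}$. In dimension four we obtain the same conclusion from $\int|Ric|^2$ alone, and show that $\int|Ric|^2$ controls $\int|Rm|^2$ linearly. This answers a question of Jiang and Wei. We also prove the codimension four theorem under a scale-invariant $L^{n/2}$ Ricci bound.

## 1. Results

Manifolds are smooth, connected, complete and of dimension $n\ge4$. We write $|U|$ for volume. Call $M$ *$\kappa$-noncollapsed* if $|B(x,r)|\ge\kappa r^n$ for all $x$ and all $r\le1$.

For closed $M$, let $\operatorname{cov}(M)$ be the least number of unit balls covering $M$. Noncollapsing gives $\operatorname{cov}(M)\le 2^n|M|/\kappa$. Define the smooth invariant
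$$\mathcal V(M)=\inf\{\operatorname{vol}(M,g'):\ |\sec_{g'}|\le1,\ \operatorname{inj}_{g'}\ge1\}.$$
By Cheeger's finiteness theorem, a bound on $\mathcal V$ allows only finitely many diffeomorphism types. The Betti numbers are at most $C(n)\mathcal V$.

### Previous results

Anderson and Cheeger [AC] proved diffeomorphism finiteness for noncollapsed manifolds with bounded diameter, $|Ric|$ and $\int|Rm|^{n/2}$. Qian [Q] weakened the Ricci hypothesis to an $L^p$ bound with $p>n/2$. Jiang and Wei [JW] weakened it to a lower bound, pointwise or in $L^p$ with $p>n/2$. Geometric flows give related results when the curvature energy is locally small [St, CCL].

For bounded Ricci curvature, Cheeger and Naber [CN] proved the codimension four theorem, and finiteness in dimension four with no hypothesis on $Rm$. Jiang and Naber [JN] bounded $\int|Rm|^2$ in all dimensions. Extensions to $Ric\in L^p$, $p>n/2$, are due to Jiang in dimension four (as reported in [JW]) and, under an additional $\epsilon$-regularity hypothesis, to Huang and Zhang [HZ].

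Jiang and Wei asked whether closed 4-manifolds with $Ric\ge-3$, $|M|\ge V$, $\operatorname{diam}\le D$ and $\int|Ric|^2\le\Lambda$ have finitely many diffeomorphism types. They proved this for Kähler surfaces.

### New results

**Theorem A.** Every closed $\kappa$-noncollapsed $n$-manifold satisfies
$$\mathcal V(M)\le C(n,\kappa)\Big(\operatorname{cov}(M)+\int_M|Rm|^{n/2}\Big).$$

**Theorem B.** Every closed $\kappa$-noncollapsed 4-manifold satisfies
$$\mathcal V(M)+\int_M|Rm|^2\le C(\kappa)\Big(\operatorname{cov}(M)+\int_M|Ric|^2\Big).$$

**Theorem C.** For $0<q<2$ there are $\epsilon,C>0$, depending on $n,\kappa,q$, such that on a $\kappa$-noncollapsed $n$-manifold
$$\int_{B(p,2)}|Ric|^{n/2}\le\epsilon\quad\Longrightarrow\quad\int_{B(p,1)}|Rm|^q\le C.$$
Every proper pointed Gromov–Hausdorff limit of $\kappa$-noncollapsed $n$-manifolds with uniformly bounded $\int|Ric|^{n/2}$ is a topological manifold outside a closed set of Hausdorff dimension at most $n-4$.

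If $\operatorname{diam}M\le D$ with $D\ge1$, rescaling gives $\operatorname{cov}(M)=1$, with $\kappa$ replaced by $\kappa(2D)^{-n}$. So Theorems A and B give diffeomorphism finiteness under an energy bound and either a volume or a diameter bound. By Bishop–Gromov, Theorem B answers the question of Jiang and Wei affirmatively. The lower Ricci bound is needed only for noncollapsing.

The exponents and the linear growth in Theorems A and B are optimal. Fix a metric on $\mathbb R^n\#(S^2\times S^{n-2})$ that is Euclidean outside a compact set, and insert $k$ very small copies into a flat torus. Then $\kappa$ and the diameter are uniform, $b_2\ge k$, and $\int|Rm|^{n/2}=Ck$. For $p<n/2$, the integral $\int|Rm|^p$ is arbitrarily small. Yang's examples [Y] show that a lower bound on total volume cannot replace noncollapsing. We do not treat $q=2$ when $n>4$.

### Method

At the critical exponent, volume ratios are not almost monotone over many scales, and harmonic coordinates give no $C^0$ control of the metric.

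Section 2 obtains compactness by a time change, an idea used under Kato bounds in [CMT]. Here the conformal factor is unbounded. Sections 3 and 4 prove $\epsilon$-regularity and codimension four together, by induction on scales, adapting the transformation and slicing ideas of [CN, CJN]. Section 5 replaces the global bubble tree by a flux identity, which gives the linear bounds.

Constants $c,C>0$ depend on $n$, $\kappa$ and parameters already fixed. We pass to subsequences freely. We use the standard consequences of doubling and Poincaré inequalities: the Sobolev, mean value, weak Harnack and John–Nirenberg inequalities, and Green function bounds [HK, SC].

## 2. Compactness

Call $B(p,R)$ *$\epsilon$-good* if $\int_{B(p,R)}|Ric|^{n/2}\le\epsilon$ and $|B(x,r)|\ge\kappa r^n$ whenever $d(p,x)+r\le R$. This condition is scale invariant.

Given a function $f$, put $\tilde g=e^{2f}g$ and $\mu=e^{2f}\operatorname{vol}_g$. The weighted manifold $(\tilde g,\mu)$ has the same Dirichlet energy and harmonic functions as $g$. Its Bakry–Émery tensor is
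$$Ric_N=Ric-(\Delta f)g-c_N\,df\otimes df,\qquad c_N=\frac{(n-2)(N-2)}{N-n}.\tag{2.1}$$
We also consider the Sobolev inequality for compactly supported functions,
$$\|\phi\|_{2n/(n-2)}^2\le C_S\|\nabla\phi\|_2^2.\tag{2.2}$$

**Lemma 2.1.** Given $C_S$ and $0<\gamma\le\gamma(n)$, there is $\epsilon>0$ with the following property. If (2.2) holds on $B(p,2)$ and $\int_{B(p,2)}|Ric|^{n/2}\le\epsilon$, there is a smooth $f$ such that:

(a) On $B(p,1)$ we have $-\Delta f\ge|Ric|+\gamma^{-1}|\nabla f|^2$, and hence $Ric_{n+n^2\gamma}\ge0$. Also $\tilde B(p,\frac12)\subset B(p,1)$.

(b) On $B=B(p,\frac1{20})$ we have $f\ge0$, $\ d\le\tilde d\le d+C\gamma$, and $\int_Be^{f/\gamma}d\mu\le C$.

Here and in the proof, $C$ depends only on $n$.

*Proof.* Choose a smooth $U\ge|Ric|$ with $\int_{B(p,2)}U^{n/2}\le2\epsilon$. For small $\epsilon$, the operator $-\Delta-U/\gamma$ is coercive on $B(p,2)$. So there is $w>0$ near $\bar B(p,1)$ with $-\Delta w=Uw/\gamma$. Put $f=\gamma\log w$ there and extend it smoothly. This gives the differential inequality in (a).

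Let $R=\tilde d(p,\partial B(p,1))$. The set $B'=\tilde B(p,R/2)$ is unchanged when $w$ is multiplied by a constant. Normalize $\inf_{B'}w=1$.

Balls well inside $\tilde B(p,R)$ satisfy doubling and Poincaré inequalities for $(\tilde g,\mu)$ with dimensional constants. Fix a small $r_0=c(n)R$. Chaining the weak Harnack inequality for the superharmonic function $w$ gives
$$\fint_{\tilde B(p,R/8)}w\,d\mu\le C,\qquad \inf_{\tilde B(x,r_0)}w\le C\ \ (x\in B'),\qquad w\ge c\big(1-\tilde d(p,\cdot)/R\big)^C\ \text{ on }\tilde B(p,R).$$
Integrating $w^{-\gamma}$ along a shortest $\tilde g$-path to $\partial B(p,1)$ gives $1\le(1+C\gamma)R$. Thus $R\ge\frac12$, which completes (a).

*A pointwise bound.* Let $x\in B'$ and $r\le2r_0$. Set $e(x,r)=C_S\gamma^{-1}\|U\|_{L^{n/2}(\tilde B(x,r),g)}$, which we may assume is at most $\frac12$. For a cutoff $\chi$ between $\tilde B(x,r)$ and $\tilde B(x,2r)$,
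$$\int|\nabla(\chi w)|^2=\int w^2|\nabla\chi|^2+\int\frac U\gamma\chi^2w^2,\qquad \int\frac U\gamma\chi^2w^2\le e(x,2r)\int|\nabla(\chi w)|^2.$$
Hence $\int|\nabla(\chi w)|^2\le Cr^{-2}\int_{\tilde B(x,2r)}w^2d\mu$. The weighted Sobolev inequality turns this into a reverse Hölder inequality. Its standard self-improvement and weak Harnack give $\fint_{\tilde B(x,2r)}w^2d\mu\le C(\inf_{\tilde B(x,r)}w)^2$. Therefore the measure $\nu=(-\Delta w)\operatorname{vol}_g$ satisfies
$$\nu(\tilde B(x,r))\le Ce(x,2r)\,r^{-2}\mu(\tilde B(x,r))\,w(x).$$
Write $w$ on $\tilde B(x,2r_0)$ as a positive harmonic function plus the Green potential of $\nu$. The Harnack inequality and the Green function bound give
$$w(x)\le C+C\int_0^{2r_0}\frac{\nu(\tilde B(x,r))}{\mu(\tilde B(x,r))}\,r\,dr\le C+Cw(x)\int_0^{4r_0}e(x,r)\frac{dr}r.$$

Call $x$ *bad* if $\int_{\tilde B(x,r)}U^{n/2}>\sqrt\epsilon\,r/R$ for some $r\le4r_0$. At other points the last integral is at most $CC_S\gamma^{-1}\epsilon^{1/n}$, so $w(x)\le C$ when $\epsilon$ is small. By Vitali's lemma, the bad points lie in $\tilde g$-balls whose radii sum to at most $10\sqrt\epsilon R$.

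*Distances.* Consider a curve in $B'$ from $x$ to $y$. Projecting by $\tilde d(x,\cdot)$ shows that its $\tilde g$-length outside those balls is at least $\tilde d(x,y)-20\sqrt\epsilon R$. Its $g$-length is therefore at least $\tilde d(x,y)-C\gamma R$. The same estimate applies to any curve up to its first exit from $B'$.

Since $w\ge1$ on $B'$, we obtain $d\le\tilde d\le d+C\gamma R$ on $\tilde B(p,R/8)$, and $B\subset\tilde B(p,R/8)$. The latter ball lies in $B(p,1)$, so $R\le C$.

*Volume.* Choose $x\in\tilde B(p,R/8)$ that is not bad. Write $\mu=e^{-\phi}\operatorname{vol}_{\tilde g}$, where $\phi=(n-2)f\ge0$ on $B'$. Along a minimizing $\tilde g$-geodesic from $x$, the mean curvature $H$ of distance spheres satisfies $(r^2H)'\le n-1+r^2\phi''$. Integration gives, as in [WW],
$$H-\phi'\le\frac{n-1}r-2\Big(\frac1r\int_0^r\phi\Big)'.$$
The weighted area element is thus at most $r^{n-1}e^{\phi(x)}$ for $r\le R/4$. So $\mu(\tilde B(x,R/4))\le C$, and (b) follows. ∎

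**Proposition 2.2.** There is $\epsilon_0>0$ such that, if $B(p,1)$ is $\epsilon_0$-good, then (2.2) holds on $B(p,c)$ with $C_S=C$. Moreover, for $x\in B(p,\frac12)$ and $r\le c$,
$$\kappa r^n\le|B(x,r)|\le Cr^n,\qquad \fint_{B(x,r)}|\phi-\bar\phi|\le Cr\Big(\fint_{B(x,Cr)}|\nabla\phi|^{3/2}\Big)^{2/3},\tag{2.3}$$
where $\bar\phi$ is the mean over $B(x,r)$.

*Proof.* On a good ball where Lemma 2.1 applies with $\gamma=\gamma(n)$, it gives (2.3) at the centre, at a definite fraction of the radius, with constants independent of $C_S$. Indeed $\mu\ge\operatorname{vol}_g$ there, and the weighted $(1,1)$-Poincaré inequality has right side $\int|\nabla\phi|e^f\le C\|\nabla\phi\|_{3/2}$. So it suffices to prove the Sobolev assertion.

Fix a large $C_S$, and then $\epsilon_0$ from Lemma 2.1. Let $\sigma(x)$ be the supremum of $r\le1$ such that (2.2) holds on $B(x,r)$. It is positive and 1-Lipschitz. Suppose $\sigma(p)<c$. Choose $x$ minimizing $\sigma(x)/(1-d(p,x))$ on $B(p,1)$, and rescale so that $\sigma(x)=1$. Then $B(x,1/c)$ is good and $\sigma\ge\frac12$ on $B(x,20)$.

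Thus (2.3) holds for all small balls in $B(x,15)$, with constants independent of $C_S$. A covering argument gives $|B(x,10)|\le C<\kappa c^{-n}$ for small $c$, so $B(x,10)\neq M$. For $\phi$ supported in $B(x,2)$, chain the local Sobolev–Poincaré inequalities, starting from a ball where $\phi=0$. This proves (2.2) on $B(x,2)$ with a constant independent of $C_S$. For large $C_S$, that contradicts $\sigma(x)=1$. ∎

A *null sequence* is a sequence of $\epsilon_i$-good balls $B(p_i,R_i)$ with $\epsilon_i\to0$ and $R_i\to R\in(0,\infty]$. By (2.3) it subconverges, on smaller concentric balls, to a metric measure space $(X,d,\mathfrak m,p)$. We call $X$ a *limit*, and call both the sequence and $X$ *global* if $R=\infty$.

By a diagonal argument, tangent cones of limits are global limits, as are cones at infinity of global limits. Write $\theta(x,r)$ for the measure of $B(x,r)$ divided by the volume of the Euclidean ball $B^n_r$.

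For a harmonic map $u$ into $\mathbb R^k$, put $h=(\langle\nabla u^a,\nabla u^b\rangle)$. On an $\mathrm{RCD}(0,n)$ space, a harmonic map with $h\equiv I$ is the projection of a splitting $\mathbb R^k\times\Sigma$ [ABS, Lemma 1.21]. We call it a *splitting map*.

**Proposition 2.3.**

(i) In a limit, $\theta(x,r)$ is nonincreasing for $r\le c(R-d(p,x))$. A global limit is $\mathrm{RCD}(0,n)$, and $\mathfrak m$ is a constant multiple of $\mathcal H^n$. If $\theta(x,\cdot)$ is constant on a global limit, it is a metric cone with vertex $x$. In particular, tangent cones and cones at infinity are metric cones.

(ii) On a global null sequence, locally bounded harmonic maps subconverge locally uniformly to a harmonic map, and $h$ converges strongly in every $L^s_{loc}$, $s<\infty$. Every harmonic map on $X$ is such a limit, of maps defined on balls with radii tending to infinity.

(iii) On a global null sequence, for every $L$ there are cutoffs $\chi_i$ between $B(p_i,L)$ and $B(p_i,2L)$ with $\|\Delta\chi_i\|_2$ bounded. If harmonic maps $u_i$ converge to a splitting map, then for every $j\ge0$,
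$$\int_{B(p_i,L)}|\nabla^2u_i|^2(1+|\nabla u_i|^2)^j\to0.\tag{2.4}$$

*Proof.* Apply Lemma 2.1 with $\gamma_i\to0$ slowly. By (b), $\tilde d_i-d_i\to0$ and $e^{2f_i}\to1$ in every $L^s$. So the weighted spaces have the same limit, and Bishop–Gromov gives monotonicity.

In the global case, do this on balls of radii $L_i\to\infty$ with $\gamma_iL_i^n\to0$. Take a Cheeger–Colding cutoff $\zeta$ at scale $cL_i$ for the weighted space [CC1]. Its squared gradient and weighted Laplacian are $O(L_i^{-2})$. Replace $f$ by $f-\log\zeta$ on the component of $\{\zeta>0\}$ containing $p_i$. The new weighted manifold is complete and unchanged where $\zeta=1$. For each fixed $N>n$, (2.1) and (a) give $Ric_N\ge-Cc_NL_i^{-2}$ once $2c_N\le1/\gamma_i$.

So $X$ is $\mathrm{RCD}(0,N)$ for all $N>n$, and hence for $N=n$. As $\mathfrak m\ll\mathcal H^n$, it is a constant multiple of $\mathcal H^n$ by [BGHZ]. The cone statement is [DG1].

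Statement (ii) follows from the stability and approximation theorems for harmonic functions [AH, §4]. Indeed $h=e^{2f}\tilde h$, and the weighted Gram matrix $\tilde h$ is locally bounded by the gradient estimate.

For (iii), weighted cutoffs satisfy $|\Delta\chi_i|\le C_Le^{2f_i}$. Put $e=1+|\nabla u_i|^2$. For $j\ge1$, Bochner's formula gives
$$\Delta e^j\ge2je^{j-1}|\nabla^2u_i|^2-2j|Ric|e^j.$$
Integrate against $\chi_i$, and use that $e^j$ converges to a constant in every $L^s_{loc}$. ∎

## 3. Harmonic charts

Let $\mathfrak r_\delta(x)$ be the supremum of $r$ such that $d_{GH}(B(y,s),B^n_s)\le\delta s$ whenever $d(x,y)+s\le r$. Distances between balls are pointed. This *Reifenberg radius* is positive and 1-Lipschitz, or identically infinite.

Let $u$ be a harmonic map whose components are independent modulo constants. Put
$$A(x,r)=\fint_{B(x,r)}h,\qquad a(x,r)=\fint_{B(x,r)}|A^{-1/2}hA^{-1/2}-I|.$$
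The matrix $A$ is positive definite by unique continuation. Regard $u_{x,r}=r^{-1}A(x,r)^{-1/2}(u-u(x))$ as a map on $(M,r^{-2}g)$.

If $a(x,r)\le\eta$, doubling shows that $A$ changes by a factor $1\pm C\eta$ between the radii $r$ and $r/2$. So, if $\eta$ is small and $a(x,\cdot)\le\eta$ on $[s,r]$,
$$c(s/r)^{1/2}A(x,s)\le A(x,r)\le C(r/s)^{1/2}A(x,s).\tag{3.1}$$
Consequently, if $a(x_i,\cdot)\le\eta$ on $[s_i,L_is_i]$ with $L_i\to\infty$, the normalized maps $(u_i)_{x_i,s_i}$ subconverge to a harmonic map $v$ of growth $O(r^{5/4})$.

Define $s_x=\sup\{r\le1:a(x,r)\ge\eta\}$, with $\sup\emptyset=0$. Suppose $u_i$ converges to a splitting map. Then $a\to0$ locally uniformly for $r\in(0,\infty)$, so $s_x\to0$ uniformly on bounded sets. Blowing up at $(x_i,s_{x_i})$, when $s_{x_i}>0$, gives a harmonic map $v$ that satisfies, at the base point,
$$A(1)=I,\qquad a(1)=\eta,\qquad a(r)\le\eta\quad(r\ge1).\tag{3.2}$$

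When $u$ is a coordinate chart, let $\omega$ be the tensor with components $\partial_cg_{ab}$. It is unchanged by affine changes of coordinates. Its norm is always taken with respect to $g$.

**Lemma 3.1.** Consider a global null sequence with $\mathfrak r_{\delta_i}(p_i)\to\infty$ and $\delta_i\to0$. Let harmonic maps $u_i$ converge to the identity of $\mathbb R^n$, and fix a small $\eta$. For large $i$, the map $u_i$ embeds $B(p_i,1/\eta)$, with uniform bi-Hölder bounds. For $x$ in this ball and $r\le1/\eta$,
$$a(x,r)\le\eta,\qquad |\{y\in B(x,r):r|\omega|(y)>\eta\}|\le\eta|B(x,r)|,\tag{3.3}$$
and $(u_i)_{x,r}$ distorts distances on its unit ball by at most $\eta$.

*Proof.* Every blow-up is $\mathbb R^n$, where harmonic maps of growth $O(r^{5/4})$ are affine. So (3.2) is impossible for every small $\eta$. Hence $a(x,r)\to0$ uniformly for bounded $x$ and $r$, and every sequence of normalized maps subconverges to an isometry. This gives the distortion bound.

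By (3.1), $cr^{1/2}I\le A(x,r)\le Cr^{-1/2}I$ for $r\le1$. A degenerate direction of $du_i(x)$ would instead give an eigenvalue $O(r^2)$, so $du_i$ is invertible. Taking $r=2d(x,y)$ gives injectivity and the bi-Hölder bounds.

Finally, $|\omega|\le C|\nabla^2v|$ wherever a normalized chart $v$ has Gram matrix close to $I$. So (2.4) gives the remaining claim. ∎

By contradiction, for each small $\eta$ there is $\delta>0$ with the following property. If $B(p,1/\delta)$ is $\delta$-good and $\mathfrak r_\delta(p)\ge1/\delta$, a chart as in Lemma 3.1 exists. Normalize it by $u(p)=0$ and $A(p,1)=I$, and call it an *$\eta$-chart*. It is an open map with small distortion, so $u(B(p,1))\supset B^n_{1/2}$.

**Proposition 3.2.** If $\eta$ is small, an $\eta$-chart satisfies the following. For $\beta\in\{0,n\}$, $\Lambda\ge1$ and $W=\min(|\omega|,\Lambda)^\beta$,
$$\int_{B(p,1)}W\big(|\omega|^4+|\nabla\omega|^2+|Rm|^2\big)\le C+C\Lambda^\beta\int_{B(p,2)}|Ric|^2.\tag{3.4}$$
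The constant $C$ is independent of $\eta$ and $\Lambda$.

*Proof.* View $\omega$ as a 1-form with values in symmetric 2-tensors. Commuting partial derivatives, and using the formula for $Ric$ in harmonic coordinates, gives
$$d^\nabla\omega=\omega*\omega,\qquad \operatorname{div}\omega=-2Ric+\omega*\omega,\qquad |Rm|\le C(|\nabla\omega|+|\omega|^2).$$
The constants are dimensional, since a linear change of coordinates makes $g_{ab}=\delta_{ab}$ at any given point.

Let $\chi$ be a 1-Lipschitz cutoff between $B(p,1)$ and $B(p,2)$. Put $\alpha=2+\beta/2$ and
$$I_1=\int\chi^{2\alpha}W|\omega|^4,\qquad I_2=\int\chi^{2\alpha}W|\nabla\omega|^2.$$
Separating the cases $\chi|\omega|\le1$ and $\chi|\omega|>1$ shows that $\chi^{2\alpha-2}W|\omega|^2\le1+\chi^{2\alpha}W|\omega|^4$.

Test the Weitzenböck formula against $\xi=\chi^{2\alpha}W\omega$:
$$\int\langle\nabla\omega,\nabla\xi\rangle\le C\int(|\omega|^2+|Ric|)|\nabla\xi|+C\int|Rm||\omega||\xi|.$$
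On the left, differentiating $W$ contributes a nonnegative term. Young's inequality gives
$$I_2\le C\Big(1+I_1+\Lambda^\beta\int_{B(p,2)}|Ric|^2\Big).\tag{3.5}$$

We absorb $I_1$ by a maximal function argument of Hedberg type. Let $F=\chi^\alpha W^{1/2}|\omega|$. Let $\mathcal M^{3/2}$ be the local maximal function of $|\nabla F|^{3/2}$, so that $\|\mathcal M\|_2\le C\|\nabla F\|_2$. Telescoping (2.3) gives
$$\fint_{B(x,r)}|F-F(x)|\le Cr\mathcal M(x).$$
If $\chi|\omega|(x)\ge1$, take $r=4\eta/|\omega|(x)\le4\eta\chi(x)$. On $B(x,r)$ we have $\chi^\alpha\le2\chi(x)^\alpha$. By (3.3), $|\omega|\le|\omega|(x)/4$ on at least half of this ball, and there $F\le F(x)/2$. Hence $|\omega|F\le C\eta\mathcal M$ at $x$. At all other points $|\omega|F\le1$. Therefore
$$I_1\le C+C\eta^2\int|\nabla F|^2\le C+C\eta^2(I_1+I_2).$$
For small $\eta$, this and (3.5) prove (3.4). ∎

Fix $\eta$ small enough for Proposition 3.2 and the next proof. Fix a corresponding $\delta$ and write $\mathfrak r=\mathfrak r_\delta$. Everything below holds for each sufficiently small $\delta$.

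Along a null sequence we may assume that the functions $\mathfrak r$ converge. Call a point of the limit *regular* if their limit is positive there, and *singular* otherwise. The regular set is open.

**Proposition 3.3.** The regular set is a smooth Ricci-flat manifold, and $\mathfrak m$ is its Riemannian volume. It is flat if also $\int|Rm|^{n/2}\to0$.

*Proof.* After rescaling, take $\eta$-charts $u_i$ at points converging to the given regular point. The case $\beta=0$ of (3.4) applies at all smaller scales and nearby centres. Together with (3.3), it gives
$$r\Big(\fint_{B(x,r)}|\omega|^2\Big)^{1/2}\le C\eta^{1/4}.$$
The function $\ell=\log(\operatorname{tr}h+\operatorname{tr}h^{-1})$ satisfies $|\nabla\ell|\le C|\omega|$, so its BMO norm is at most $C\eta^{1/4}$. It is bounded by $C$ on half of $B(p_i,1)$. By John–Nirenberg, $e^\ell$ is bounded in $L^s(B(p_i,1))$, where $s$ can be made as large as required by the choice of $\eta$.

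Converting between intrinsic and coordinate norms or measures costs only fixed powers of $e^\ell$. So on $B^n_{1/2}$, the matrices $g_i^{\pm1}$ are bounded in a high $L^s$ space, $\partial g_i$ is bounded in $L^3$, and $\partial^2g_i$ is bounded in $L^{3/2}$. Hence $g_i\to g_\infty$ almost everywhere, together with first derivatives. We can therefore pass to the limit in the harmonic coordinate equations
$$\partial_a(\sqrt{\det g}\,g^{ab})=0,\qquad \partial_a(\sqrt{\det g}\,g^{ab}\partial_bg_{cd})=\sqrt{\det g}\,\big(Q_{cd}(g,\partial g)-2R_{cd}\big),$$
where $Q$ is quadratic in $\partial g$. The Ricci term tends to zero.

Now take $\beta=n$ in (3.4). Letting $i\to\infty$ and then $\Lambda\to\infty$ gives $\omega_\infty\in L^{n+4}$. Thus $g_\infty^{\pm1}\in W^{1,n+1}$, so $g_\infty$ is continuous and nondegenerate. Elliptic regularity makes it smooth and Ricci-flat. The curvature tensors converge as distributions, which gives the flatness assertion.

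The maps $u_i$ converge to a bi-Hölder chart $u$ that sends $\mathfrak m$ to $\operatorname{vol}_{g_\infty}$. Blow up at any point $x$ of this chart. By continuity of $g_\infty$, the normalized maps along a diagonal sequence converge to a splitting map into $\mathbb R^n$. By dimension, it is an isometry. Hence
$$|u(y)-u(x)|_{g_\infty(u(x))}/d(x,y)\to1\quad\text{as }y\to x.$$
So $u$ preserves lengths and is a local isometry. ∎

## 4. $\epsilon$-regularity and codimension four

We use two standard consequences of Anderson's $\epsilon$-regularity theorem [A], the first combined with the rigidity of round Einstein metrics. For some $\delta_0(n)<\frac14$:

- A closed Einstein manifold $Y^m$, $2\le m<n$, with $Ric=m-1$ and $|Y|\ge(1-\delta_0)|S^m|$ is the round sphere.
- If $\bar B(x,\frac12)$ is compact in a Ricci-flat $n$-manifold and $\theta(x,\frac12)\ge1-\delta_0$, then $\mathfrak r_{\delta/2}(x)\ge2c_1$, where $c_1=c_1(n,\delta)\in(0,\frac18)$.

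By volume convergence [DG2], there is $\delta_1(n)>0$ with the following property. In a noncollapsed $\mathrm{RCD}(0,n)$ space, $d_{GH}(B(x,1),B_1^n)\le\delta_1$ implies $\theta(y,\frac12)\ge1-\delta_0$ on $\bar B(x,\frac12)$. We assume $\delta\le\delta_1$. Consider the implication
$$d_{GH}(B(x,r),B^n_r)\le\delta_1r\quad\Longrightarrow\quad\mathfrak r(x)\ge c_1r.\tag{P}$$

Call a global null sequence *tame* if, for each $L$ and all large $i$, (P) holds for $x\in B(p_i,L)$ and $r\le\frac12$. Blow-ups of tame sequences are tame, and satisfy (P) at every bounded scale.

In a tame limit, the regular points are exactly those with a Euclidean tangent cone. Such points exist [DG2], so $\mathfrak m=\mathcal H^n$ by Proposition 3.3.

**Lemma 4.1.** A tame limit cannot be a cone $\mathbb R^k\times C(Y)$ with $k\in\{n-2,n-1\}$ whose singular set is exactly $\mathbb R^k\times\{o\}$.

*Proof.* Suppose it is, with $p=(0,o)$. Let harmonic maps $u_i$ converge to the projection onto $\mathbb R^k$.

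*Step 1: a small measure.* Put $\Xi=du_i^1\wedge\dots\wedge du_i^k$ and $J_i=|\Xi|=\sqrt{\det h}$. Kato's inequality and $\Delta\nabla u_i^a=Ric(\nabla u_i^a)$ give, as distributions,
$$\Delta J_i\ge-|\Delta\Xi|\ge-F_i,\qquad F_i=C\big(|Ric||\nabla u_i|^k+|\nabla^2u_i|^2|\nabla u_i|^{k-2}\big).$$
By (2.4), $F_i\to0$ in $L^1_{loc}$. So the measure $\nu_i=|\Delta J_i|$ satisfies
$$\int\chi_i\,d\nu_i\le\int(J_i-1)\Delta\chi_i+2\int\chi_iF_i\to0.$$
Choose $\lambda_i\downarrow0$ with $\nu_i(B(p_i,3))\le\lambda_i^2$.

*Step 2: stopping balls carry mass.* Define $s_x$ using any small threshold $\eta'$. We claim that for large $i$, every $x\in B(p_i,2)$ with $s_x>0$ has a radius $r\in[s_x,1]$ with
$$\nu_i(B(x,r))\ge\lambda_ir^{n-2}\sqrt{\det A(x,r)}.\tag{4.1}$$
Otherwise, blow up at failing points to get a map $v$ satisfying (3.2) with $\eta'$.

By (3.1), the Jacobians of the normalized maps have Laplacians whose mass tends to zero on each fixed ball. On such a ball, the solution of $-\Delta\phi=1$ with zero boundary values is uniformly bounded, by (2.2). By duality, the Jacobians differ from their harmonic replacements by $o(1)$ in $L^1$. So the Jacobian $J$ of $v$ is nonnegative and harmonic. By Liouville's theorem it is constant.

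Since $a(r)\le\eta'$, we have $\sqrt{\det A(r)}\le2J$ for $r\ge1$. Each function $h(\xi,\xi)=|\nabla(\xi\cdot v)|^2$ is subharmonic, by the Bochner inequality on $\mathrm{RCD}(0,n)$ spaces. The mean value inequality therefore gives $A(r)\ge cA(1)=cI$. It follows that $A(r)$ is bounded, and then that $h$ is bounded.

For a bounded subharmonic function $\phi$, weak Harnack gives $\fint_{B_r}(\sup\phi-\phi)\to0$ as $r\to\infty$. Applying this to each $h(\xi,\xi)$ yields
$$A(r)\to A_\infty>0,\qquad h\le A_\infty,\qquad \fint_{B_r}|h-A_\infty|\to0.$$
Thus $\det h=J^2=\det A_\infty$, which forces $h\equiv A_\infty$. This contradicts $a(1)=\eta'$ and proves (4.1).

*Step 3: a good fibre.* For a ball as in (4.1), the map $A(x,r)^{-1/2}u_i$ has oscillation at most $Cr$ on $B(x,5r)$, by (3.1), (2.3) and the mean value inequality. As $k\ge n-2$,
$$|u_i(B(x,5r))|\le Cr^k\sqrt{\det A(x,r)}\le C\lambda_i^{-1}\nu_i(B(x,r)).$$
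By Vitali's lemma, the image of $\{s_x>0\}\cap B(p_i,2)$ has measure at most $C\lambda_i$. Let $\eta'=\eta_i'\to0$ slowly. We obtain $z_i\to0$ such that $a(x,r)\le\eta_i'$ for all $r\le1$ and all $x\in u_i^{-1}(z_i)\cap B(p_i,2)$.

*Step 4: blow-up along the fibre.* Every regular point of the limiting fibre is a limit of points in the approximating fibres. Indeed, in the charts of Proposition 3.3 the maps converge uniformly to a submersion, and Brouwer degree applies on a transverse disc. In particular, the fibres accumulate at the singular point $p$.

Let $x_i$ minimize $\mathfrak r$ on $u_i^{-1}(z_i)\cap\bar B(p_i,1)$. Then $\mathfrak r(x_i)\to0$ and $x_i\to p$. Rescale so that $\mathfrak r(x_i)=1$. By Step 3, the normalized maps converge to the projection of a splitting $\mathbb R^k\times\Sigma$.

By the degree argument and minimality, the limiting Reifenberg radius is at least 1 at every regular point of $\{0\}\times\Sigma$. These points form a nonempty open and closed subset of the fibre. So $\Sigma$ is a complete smooth Ricci-flat manifold of dimension at most two. It has Euclidean volume growth, so it is Euclidean. Then (P) forces $\mathfrak r(x_i)\to\infty$, a contradiction. ∎

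We use the usual *dimension reduction*. Start with a tangent cone at a singular point of a tame limit. If it is $\mathbb R^k\times C(Y)$ and has a singular point off $\mathbb R^k\times\{o\}$, pass to a tangent cone there. This increases $k$ and does not decrease the density.

The process ends with a cone whose singular set is exactly $\mathbb R^k\times\{o\}$. By Lemma 4.1, $k\le n-3$. So $Y$ is a closed smooth Einstein manifold of dimension at least two, and it is not the unit sphere. Therefore **singular points of tame limits have density less than $1-\delta_0$**.

**Theorem 4.2.** There are $\epsilon,L>0$ such that (P) holds whenever $B(x,Lr)$ is $\epsilon$-good.

*Proof.* Take counterexamples with $\epsilon_i\to0$ and $L_i\to\infty$. If (P) also fails at some $(y,s)$ with $s\le r/2$ and $d(x,y)\le L_ir/2$, replace $(x,r)$ by $(y,s)$. The balls $B(x,L_ir)$ are nested under this operation. It terminates, because $\mathfrak r$ has a positive lower bound on compact sets.

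Rescale the final pairs to $(x_i,1)$. The sequence is now tame. In the limit, densities on $\bar B(x,\frac12)$ are at least $1-\delta_0$, so this ball is regular. Hence $\mathfrak r_{\delta/2}(x)\ge2c_1$ in the limit space.

Regularity gives an $r_0>0$ such that, for large $i$, all balls in $B(x_i,c_1)$ of radius at most $r_0$ satisfy the $\delta$-Reifenberg condition. For radii in $[r_0,c_1]$, the condition follows from Gromov–Hausdorff convergence. Thus $\mathfrak r(x_i)\ge c_1$, a contradiction. ∎

In particular, every global null sequence is tame. If its limit is $\mathbb R^n$, then $\mathfrak r_\delta(p_i)\to\infty$ for every small $\delta$, so Lemma 3.1 applies to it.

**Theorem 4.3.**

(i) The singular set of a global limit has Hausdorff dimension at most $n-4$.

(ii) If $n=4$, every limit has discrete singular set. Every global limit that is a cone is $\mathbb R^4/\Gamma$, with $\Gamma$ acting freely on $S^3$.

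(iii) If $\int|Rm|^{n/2}\to0$ along the null sequence, the limit is regular and flat everywhere.

*Proof.* (i) By the stratification theorem [DG2], it suffices to show that a cone limit splitting $\mathbb R^{n-3}$ is Euclidean. By dimension reduction, we need only exclude $X=\mathbb R^{n-3}\times C(\mathbb{RP}^2)$.

The transition maps of our charts converge locally uniformly, so orientations pass to the regular set. The regular set of $X$ is not orientable. Hence balls of some fixed radius about $p_i$ are not orientable, and the two lifts of $p_i$ to the orientation cover stay at bounded distance.

These covers form a global null sequence. Their limit has asymptotic volume ratio $2\cdot\frac12=1$, so it is $\mathbb R^n$. The deck involutions $\iota_i$ converge to an isometry $\iota$ with $\iota^2=1$. Choose the origin so that $\iota$ is linear.

Take harmonic maps $u_i$ converging to the identity, and replace them by $\frac12(u_i+\iota\circ u_i\circ\iota_i)$. They still converge to the identity, and now $u_i\circ\iota_i=\iota\circ u_i$. By Lemma 3.1, $u_i$ has exactly one zero in a large ball. This zero is fixed by $\iota_i$, which is impossible.

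(ii) Tangent cones away from the vertex of a cone split a line, so they are Euclidean by the above. The cross-section is therefore a smooth Einstein 3-manifold, hence $S^3/\Gamma$. If singular points of a limit accumulated at $x$, some tangent cone at $x$ would have a singular point at distance one from its vertex.

(iii) Suppose $x_i$ converges to a singular point. For a small fixed $s$, minimize $\mathfrak r(y)/(s-d(x_i,y))$ on $B(x_i,s)$, and rescale so that $\mathfrak r=1$ at the minimizer. The resulting global limit is regular everywhere, flat and of Euclidean volume growth. So it is $\mathbb R^n$, contradicting Theorem 4.2. ∎

*Proof of Theorem C.* After decreasing $\kappa$, we may assume $B(p,2)$ is $\epsilon$-good. Put $\alpha=n-2q>n-4$.

There are $L\ge4$ and $\epsilon,c>0$ with the following property. If $B(x,Lr)$ is $\epsilon$-good, there are finitely many balls $B(x_j,r_j)$, with $x_j\in B(x,2r)$ and $r_j\le r/2$, such that
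$$\sum r_j^\alpha\le\tfrac12r^\alpha,\qquad \mathfrak r\ge cr\ \text{ on }B(x,r)\setminus\bigcup B(x_j,r_j).$$
Indeed, rescaled counterexamples would have a global limit. By Theorem 4.3(i), its singular set in the closed unit ball has such a finite cover, and this cover transfers to the sequence.

Iterating, and using (2.3), gives $\int_{B(x,r)}\mathfrak r^{-2q}\le Cr^\alpha$. The remainder in the iteration tends to zero because $\mathfrak r$ is locally bounded below. Hence
$$\int_{B(p,3/2)}\min(\mathfrak r,1)^{-2q}\le C.\tag{4.2}$$
By (3.4) with $\beta=0$, $\fint_{B(x,r)}|Rm|^2\le Cr^{-4}$ for $r=c\min(\mathfrak r(x),1)$. A Vitali covering by these balls, Hölder's inequality and (4.2) give the curvature bound.

For a convergent sequence with bounded energy, pass to limits of the functions $\mathfrak r$ and the measures $|Ric|^{n/2}\operatorname{vol}$. Where the limiting radius is positive, the limit space is a topological manifold by the intrinsic Reifenberg theorem [CC2, Appendix 1].

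Estimate (4.2) applies, after rescaling, near every point except finitely many atoms of the limiting measure. With noncollapsing, it covers $\{\mathfrak r<s\}$ locally by $O(s^{2q-n})$ balls of radius $s$. So the zero set of the limiting radius has dimension at most $n-2q$. Let $q\to2$. ∎

## 5. Counting

The next lemma replaces monotonicity over many scales. It is in the spirit of the volume growth arguments of Tian and Viaclovsky [TV].

**Lemma 5.1.** Let $\vartheta_i:[a_i,b_i]\to\mathbb R$ be continuous and uniformly bounded. Assume:

1. For each $L$, $\ \limsup_i\sup_{0\le s'-s\le L}(\vartheta_i(s')-\vartheta_i(s))\le0$.
2. If a subsequence converges uniformly to a constant on subintervals whose lengths tend to infinity, that constant belongs to a fixed countable set.

Then $\limsup_i(\vartheta_i(b_i)-\vartheta_i(a_i))\le0$.

*Proof.* Otherwise, along a subsequence, choose $\Theta$ outside the countable set with $\lim\vartheta_i(a_i)<\Theta<\lim\vartheta_i(b_i)$. Let $s_i$ be the first point where $\vartheta_i=\Theta$. By (1), $s_i-a_i\to\infty$, and $\vartheta_i\to\Theta$ uniformly on $[s_i-L,s_i]$ for every $L$. This contradicts (2). ∎

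**Lemma 5.2.** Let $n=4$. There are $\epsilon,C>0$ such that for every $\epsilon$-good ball $B(p,1)$ there is a nonempty set $Q$ of at most $C$ points with $d(\cdot,Q)\le C\mathfrak r$ on $B(p,\frac12)$.

*Proof.* It suffices to prove this along a subsequence of any null sequence, with $C$ depending on the sequence. By Theorem 4.3(ii), it then suffices to work near one singular point $x$ of the limit. Its density is $1/k$ for an integer $k\ge2$. As in [CN], we use induction on $k$, over all null sequences. Regular points give the case $k=1$.

Fix $\Theta$ with $1/k<\Theta<\min(\frac34,\frac1{k-1})$. Choose a small $s$ such that $x$ is the only singular point in $\bar B(x,s)$, and let $x_i\to x$. Choose $y_i\in\bar B(x_i,s)$ and $r_i>0$ with $\theta(y_i,r_i)=\Theta$ and $r_i$ minimal. Then $r_i\to0$. Also $y_i\to x$, since blow-ups at regular points have volume ratios at least $1-\delta_0>\frac34$.

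The blow-up $X'$ at $(y_i,r_i)$ has all densities at least $\Theta$. The induction hypothesis therefore gives the required sets on $B(y_i,Lr_i)$, for each fixed $L$. The cone at infinity of $X'$ has density at most $\Theta$, hence at most $1/k$.

Now let $r_i\ll\lambda_i\ll1$. Lemma 5.1 applies to $t\mapsto\theta(y_i,e^t)$, by Proposition 2.3(i) and Theorem 4.3(ii). Comparing with the scales $Lr_i$, and letting $L\to\infty$, gives $\limsup\theta(y_i,\lambda_i)\le1/k$. Comparing with fixed scales tending to zero gives $\liminf\theta(y_i,\lambda_i)\ge1/k$.

So every such intermediate blow-up is a cone, and is regular away from its vertex. By contradiction, there are $L,s',c>0$ such that, for large $i$, $\mathfrak r(z)\ge c\,d(z,y_i)$ whenever $Lr_i\le d(z,y_i)\le s'$. Add $y_i$ to the set given by the induction hypothesis. ∎

From now on $M$ is closed, and we treat two cases together.

- **Case A:** the definition of a good ball also requires $\int|Rm|^{n/2}\le\epsilon$.
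- **Case B:** $n=4$, and the definition is unchanged.

Given finitely many pairs $(p_j,r_j)$, $1\le j\le m$, with $r_j>0$, set
$$P=\{p_j\},\qquad \rho=\min_j\big(d(\cdot,p_j)+r_j\big),\qquad \hat g=\rho^{-2}g,\qquad t=\log\rho.$$
Call the family *$\epsilon$-admissible* if every ball $B(x,\rho(x)/5)$ is $\epsilon$-good. For small $\epsilon$, (2.3) shows that $\hat g$-balls of radius $r\le c$ have volume comparable to $r^n$. So balls of any fixed radius have uniformly bounded volume and covering numbers.

Define the flux
$$\mathcal D(\chi)=\int\langle\hat\nabla\chi,\hat\nabla t\rangle\,d\operatorname{vol}_{\hat g}=\int\rho^{1-n}\langle\nabla\chi,\nabla\rho\rangle\,d\operatorname{vol}_g.$$
As a distribution, $\mathcal D=\Delta(\rho^{2-n})/(n-2)$. The counting argument rests on the identity $\mathcal D(1)=0$.

**Lemma 5.3.** Take $\epsilon_i$-admissible families with $\epsilon_i\to0$, and points $x_i$ with $\hat d(x_i,P_i)\to\infty$. Normalize $\rho(x_i)=1$, and let $X$ be a pointed limit of $(M_i,\hat g_i,x_i)$. Then:

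(i) $\mathcal D(\chi_i)\to\mathcal D(\chi)$ for uniformly Lipschitz $\chi_i\to\chi$ with uniformly bounded supports.

(ii) $\mathcal D$ is a nonnegative measure on $X$.

(iii) If $\mathcal D=0$, then $X=\mathbb R\times S^{n-1}/\Gamma$, with $t$ the first coordinate, $\Gamma$ acting freely, and $|\Gamma|\le C_0(n,\kappa)$.

*Proof.* With the metric $g=\rho^2\hat g$, the space $X$ is locally a limit of a null sequence. By Theorem 4.3, it is smooth and flat in Case A, and Ricci-flat outside a discrete set in Case B.

On $M_i$, the function $\rho$ decreases at unit speed along a shortest path to a point $p_j$ realizing the minimum. These paths have $\hat g$-lengths tending to infinity. So from each $y\in X$ there is a $g$-geodesic $\sigma:[0,\rho(y))\to X$ with $\rho(\sigma(s))=\rho(y)-s$. It is minimizing because $\rho$ is 1-Lipschitz. In particular, $|\nabla\rho|=1$ almost everywhere, both on $M_i$ and on $X$.

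In the charts of Proposition 3.3, the differentials $d\rho_i$ therefore converge weakly and their norms converge. So they converge strongly. Small neighbourhoods of the singular points contribute little to $\mathcal D$. This proves (i).

The interior of $\sigma$ avoids the singular points, since a nontrivial cone $\mathbb R^4/\Gamma$ contains no line. For regular $y$, use $\rho(\sigma(s))+d(\sigma(s),\cdot)$ as an upper barrier for $\rho$, and let $s\to\rho(y)$. Laplacian comparison along $\sigma$ gives $\Delta\rho\le(n-1)/\rho$, that is, $\mathcal D\ge0$. This extends across the isolated singular points by cutting off, which proves (ii).

If $\mathcal D=0$, then $\rho$ is smooth on the regular set and $\Delta\rho=(n-1)/\rho$. Bochner's formula gives $\nabla^2\rho=(g-d\rho^2)/\rho$. Blowing up $\nabla\rho$ at a singular point would give a parallel unit field on $(\mathbb R^4\setminus0)/\Gamma$, which is impossible.

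So $X$ is smooth, and $\hat\nabla t$ is parallel. Since $\hat g$ is complete, $X=\mathbb R\times Y$, and $g$ is the cone metric over $Y$. In both cases $Y$ has constant curvature one. Noncollapsing bounds $|\Gamma|$. ∎

There are only finitely many cylinders as in (iii), up to isometry. In the rest of this section, distances refer to $\hat g$.

Fix a small $\tau>0$. Call $x$ *$\tau$-cylindrical* if $\hat d(x,P)>1/\tau$ and $\hat B(x,1/\tau)$ has a pointed $\tau$-Gromov–Hausdorff approximation by a ball in one of these cylinders, matching $t$ with the height up to $\tau$. For such $x$, put
$$N_x=\{y\in\hat B(x,10):|t(y)-t(x)|<1\}.$$
Let $Z$ be the complement of the union of these sets. It contains $P$ and no cylindrical point.

The cross-sections have diameter at most $\pi$, so $N_x\subset\hat B(x,4)$. Two such sets that meet therefore coincide over the intersection of their $t$-ranges. Hence they stack into disjoint open *tubes*. A tube $T$ has $t(T)=(a,b)$, its level sets have diameter at most 4, and its boundary lies in $Z\cap\{t=a\text{ or }t=b\}$.

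**Proposition 5.4.** For each small $\tau$ there are $\epsilon,C>0$ such that, for every $\epsilon$-admissible family of $m$ pairs, $Z$ is covered by $Cm$ unit $\hat g$-balls and there are at most $Cm$ tubes.

*Proof.* Put $\psi_x^K=(1-\hat d(x,\cdot)/K)_+$. We first establish three estimates. Each holds when $\epsilon$ is small enough and the support in question is far enough from $P$.

**(a)** *There are $K\ge1$ and $c_0>0$, depending on $\tau$, such that $\mathcal D(\psi_x^K)\ge c_0$ if $x$ is not cylindrical.*

Otherwise, for each integer $K$ there is a limit based at noncylindrical points with $\mathcal D=0$ on the ball of radius $K$. A diagonal sequence of noncylindrical points then has a limit with $\mathcal D\equiv0$. This limit is a cylinder by Lemma 5.3, a contradiction.

**(b)** *Given $K',\lambda>0$, we have $\mathcal D(\chi)\ge-\lambda$ for every $K'$-Lipschitz $\chi:M\to[0,1]$ supported in a ball of radius $K'$.*

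This follows from Lemma 5.3(i) and (ii) by compactness.

**(c)** On a tube $T$, put $\vartheta(s)=\operatorname{vol}_{\hat g}(T\cap\{s<t<s+1\})$. Let $\varphi(s)=\min(s_+,1)$. For $a<s\le s'<b-1$, the function $\zeta=(\varphi(t-s)-\varphi(t-s'))1_T$ is nonnegative, and
$$\mathcal D(\zeta)=\vartheta(s)-\vartheta(s').$$
*Given $\lambda>0$, this quantity is at least $-\lambda$, however long the tube is.*

To see this, apply Lemma 5.1 to a sequence of counterexamples. Its first hypothesis is (b). If $\vartheta$ tends to a constant on longer and longer intervals, the limit based at their midpoints has $\mathcal D=0$. The constant is then $|S^{n-1}|/|\Gamma|$, which verifies the second hypothesis.

Now let $z_1,\dots,z_l$ be a maximal $2K$-separated subset of $Z$. The tubes are disjoint, and each contains a ball of definite size within bounded distance of $Z$. So there are at most $C(K)l$ tubes.

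For each tube with $b-a\ge2K+2$, let $\zeta_T$ be the function in (c) with $s=a+K$ and $s'=b-K-1$. The functions $\zeta_T$ and $\psi^K_{z_j}$ are positive on disjoint sets. Thus we can write
$$1=\sum_{j=1}^l\psi^K_{z_j}+\sum_T\zeta_T+\sum_{j=1}^l\chi_j.$$
Here the nonnegative remainder has been split, by a partition of unity, into $C(K)$-Lipschitz functions $\chi_j$ supported in $\hat B(z_j,C(K))$.

Apply $\mathcal D$. Each term has absolute value at most $C(K)$. At most $C(K,L)m$ terms have support within distance $L$ of $P$. Estimates (a)–(c) apply to the others, so
$$0=\mathcal D(1)\ge c_0l-C(K)\lambda l-C(K,L)m.$$
Choose $\lambda=c_0/(2C(K))$, and then $L$ and $\epsilon$ as required by (a)–(c). This gives $l\le Cm$. ∎

## 6. Proof of Theorems A and B

Let $E$ be the measure $|Rm|^{n/2}\operatorname{vol}$ in Case A and $|Ric|^2\operatorname{vol}$ in Case B. In Case A, multiply $E$ by a dimensional constant so that it also dominates $|Ric|^{n/2}\operatorname{vol}$. Put $\mathcal E=\operatorname{cov}(M)+E(M)$.

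**Step 1: an admissible family.** Given $\epsilon$, let
$$r(x)=\sup\{r\le1:E(B(x,r))\le\epsilon\}.$$
This function has a positive lower bound. Among the balls $B(x,r(x))$ with $r(x)<1$, successively select disjoint balls $B(p_j,r_j)$, each with radius at most twice the infimum of those still available. Each has energy $\epsilon$, so there are at most $E(M)/\epsilon$ of them. Every ball in the collection meets a selected ball with $r_j\le2r(x)$.

Add the centres of a minimal cover by unit balls, with $r_j=1$. Then $\rho\le5r$ everywhere. So the family is $\epsilon$-admissible, and $m\le C(\epsilon)\mathcal E$.

**Step 2: regularity at scale $\rho$.** We arrange that $\mathfrak r\ge c_2\rho$, with $c_2$ independent of $\epsilon$ once $\epsilon$ is small.

In Case A, this follows from Theorem 4.3(iii) by compactness.

In Case B, apply Proposition 5.4 with a fixed small $\tau$. On the tubes, $\mathfrak r\ge c\rho$ by Theorem 4.2. Cover $Z$ by $Cm$ balls $B(x,\rho(x)/10)$, and apply Lemma 5.2 to their doubles. Add all the resulting points to the family, with radii $\min_M\mathfrak r$. This decreases $\rho$, so it preserves admissibility. It multiplies $m$ by at most $C$, and gives $\mathfrak r\ge c_2\rho$ everywhere.

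**Step 3: smoothing.** We use two known results.

- *Reconstruction* [F, Theorem 1]. Suppose a length space of diameter greater than $r$ has all its $r$-balls $\delta r$-close to $B^n_r$, with $\delta\le\delta(n)$. Then it is $(1+C\delta,C\delta r)$-quasi-isometric to a complete manifold with $|\sec|\le C\delta r^{-2}$ and $\operatorname{inj}\ge r/2$. Here $C=C(n)$. Ricci flow for time $r^2$ changes this metric by a factor $1+O(\delta)$ and bounds all curvature derivatives at scale $r$.
- *Stability* [G, 8.19; P]. Suppose two manifolds have such bounded geometry at scale $r$. A map from an open subset of one to the other that is a $\delta r$-Gromov–Hausdorff approximation on each $r$-ball is, away from the boundary, close to a local diffeomorphism. Under it the metrics are $C^2$-close at scale $r$, and the errors tend to zero with $\delta$. This is local Cheeger–Gromov compactness followed by centre-of-mass gluing. If the original map is injective up to errors $O(\delta r)$, the new one is an embedding.

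We take $\delta$ small enough for these results. Fix $r_1=c\min(c_2,\delta)$, smaller than the injectivity radii of our cylinders. For every $r\le r_1$, all $r$-balls of $(M,\hat g)$ are $C(n)\delta r$-close to Euclidean balls.

Let $M_j$ be the reconstruction at scale $2^{-j}r_1$. Stability shows that $M_j$ and $M_{j+1}$ are diffeomorphic. For large $j$, it also shows that $M_j$ is diffeomorphic to $M$. Indeed, $\hat g$ is uniformly close to a smooth metric, which has bounded geometry at sufficiently small scales. This is the intrinsic Reifenberg argument of [CC2].

Thus $M_0$ is diffeomorphic to $M$, has bounded geometry at the definite scale $r_1$, and is $(1+C\delta,C\delta r_1)$-quasi-isometric to $(M,\hat g)$.

**Step 4: shortening the tubes.** Choose $\tau$ small in terms of $\delta$ and $r_1$. Then fix $\epsilon$ so that Proposition 5.4 applies. This order is legitimate because $c_2$ does not depend on $\epsilon$.

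Consider a tube with $b-a\ge100$, and choose cylindrical points at bounded intervals along it. Successive cylinder approximations differ by an approximate isometry that almost preserves height. By compactness, their cross-sections are the same space form $Y$, and this map is close to a height-preserving isometry.

Correct the approximations successively by these isometries, and concatenate them. Errors do not accumulate, since the corrections are exact isometries. We obtain a map
$$[a+10,b-10]\times Y\to M$$
that almost preserves height and is a $\delta r_1$-approximation on every interior ball of radius 5. It is therefore injective up to errors $O(\delta r_1)$.

Compose it with the quasi-isometry to $M_0$, and apply stability. This gives an embedding of $[a+20,b-20]\times Y$ in $M_0$, on which the metric is $C^2$-close to the product metric at scale $r_1$. Different tubes give disjoint images.

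The complement of the middle pieces $[a+30,b-30]\times Y$ lies within bounded distance of the image of $Z$. By Proposition 5.4, its volume is at most $Cm$.

Interpolate to the product metric near both ends of each embedded cylinder. Then replace each middle piece by a product of length one. This does not change the diffeomorphism type. The resulting metric has $|\sec|\le C$, $\operatorname{inj}\ge c$ and volume at most $Cm$. After rescaling,
$$\mathcal V(M)\le Cm\le C\mathcal E.$$
This proves Theorem A and the topological part of Theorem B.

Finally, in dimension four the Chern–Gauss–Bonnet formula gives
$$\int_M|Rm|^2=32\pi^2\chi(M)+\int_M\big(4|Ric|^2-\mathrm{Scal}^2\big).$$
Applied to the metrics defining $\mathcal V$, the same formula gives $|\chi(M)|\le C\mathcal V(M)$. This completes the proof of Theorem B. ∎
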